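\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,esint,a4wide,hyperref}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\data}{\mathit{data}}
\newcommand{\br}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

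\begin{document}

\title[De Giorgi type theorem for anisotropic equations]{The exact range of De Giorgi's theorem for anisotropic parabolic and elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents for which bounded weak solutions to $u_t=\sum_i\pa_i(b|\pa_iu|^{p_i-2}\pa_iu)$ are continuous for every measurable $b$ lying between two positive constants. Let $p=\min_i p_i$. The elliptic equation has this property if and only if $1/p+\sum_{p_i>p}1/p_i\le1$. The parabolic equation has it if and only if either this inequality holds and $p\ge2$, or all exponents are equal. In particular, continuity can fail when the exponents are arbitrarily close. The same classification holds for the double-phase equation whose $q$-phase acts in prescribed directions. H\"older continuity is proved by applying De Giorgi's method to traces on a subspace. The discontinuous solutions come from explicit self-similar fields and convex integration.
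\end{abstract}

\maketitle

\section{Introduction}

We study the continuity of bounded weak solutions to the directional double-phase equation
\begin{align}\label{dp}
u_t-\dv\big(b(z)|\na u|^{p-2}\na u\big)-\dv_y\big(b(z)|\na_yu|^{q-2}\na_yu\big)=0,\qquad 1<p<q,
\end{align}
where $y$ consists of $d$ of the $n$ space variables, $1\le d<n$, and to the anisotropic equation
\begin{align}\label{an}
u_t-\sum_{i=1}^n\pa_i\big(b(z)|\pa_iu|^{p_i-2}\pa_iu\big)=0,\qquad 1<p_i<\infty.
\end{align}
Here $z=(x,t)$, and $b$ is a measurable function lying between two positive constants. Time-independent solutions of \eqref{an}, with $b=b(x)$, are the local minimizers of $\int b\sum_i\frac1{p_i}|\pa_iu|^{p_i}\,dx$.

In the usual double-phase operator the second phase is $a(z)|\na u|^{q-2}\na u$ with $0\le a\in C^{\alpha,\alpha/2}$. It is switched off at certain points, whereas in \eqref{dp} it is switched off in certain directions. For the usual operator, Kim \cite{K} proved Calder\'on-Zygmund estimates when $b$ has vanishing mean oscillation and $2\le p<q\le p+\frac{2\alpha}{n+2}$. If $b$ is only measurable, one cannot expect more of the gradient than the higher integrability of \cite{KKM}. The basic question is then whether De Giorgi's theorem \cite{DG} survives, that is, whether bounded solutions are H\"older continuous. For the usual operator this is true when $2\le p<q\le p+\alpha$, see \cite{KMS}, and \cite{CM} for the elliptic case. For anisotropic growth it is a long-standing open problem, even for elliptic equations. See the discussions in \cite{DGV16,CMV}.

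We solve this problem for all exponents. With $p=\min_ip_i$, the answer is governed by the condition
\begin{align}\label{C}
\frac1p+\sum_{p_i>p}\frac1{p_i}\le1.
\end{align}
The smallest exponent is counted once, whatever its multiplicity, and the others are counted with multiplicity. De Giorgi's theorem holds for the elliptic equation exactly when \eqref{C} holds. It holds for the parabolic equation exactly when all exponents are equal, or \eqref{C} holds and $p\ge2$. For \eqref{dp}, condition \eqref{C} reads $q\ge dp/(p-1)$. This is a lower bound on $q$, in contrast with the gap conditions of double-phase theory.

The proof of continuity rests on a trace estimate. Lowering the level in De Giorgi's method makes the intrinsic boxes collapse onto the subspace of the directions with exponent $p$. Under \eqref{C}, functions of finite energy have a trace on this subspace, and the trace cannot jump. We apply De Giorgi's measure shrinking argument to the trace at one well-chosen time and then propagate positivity forward.

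The counterexamples are built in two steps. We first write down a discontinuous function $v$, invariant under the anisotropic dilations, and a field $V$ with $v_t=\dv V$, such that $V\cdot\na v$ is comparable to the energy density. We then add fine oscillations, which change $v$ by a continuous function and turn $V$ into a scalar multiple of the model flux.

The boundedness assumption is natural. Unbounded anisotropic minimizers were found by Giaquinta \cite{G} and Marcellini \cite{M}, and conditions for local boundedness are given in \cite{FS}. For constant $b$, Lipschitz regularity of bounded minimizers with $p_i\ge2$ is proved in \cite{BB}, and a parabolic Harnack inequality in a slow diffusion range in \cite{CMV}. The closest results with rough coefficients are of two kinds. DiBenedetto, Gianazza and Vespri \cite{DGV16} obtain H\"older continuity when $\max p_i-\min p_i$ is small in terms of the ellipticity constants. The papers \cite{LS,LSV,CSV} treat special elliptic equations with two exponents, one of which is $2$.

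Several of our tools are borrowed. Intrinsic scaling and De Giorgi lemmas with initial data come from \cite{D,DGV12}. Proving an intermediate value lemma by compactness is an idea used in \cite{CV}. Pairing a function of degree zero with a solenoidal field goes back to Zhikov's examples of the Lavrentiev phenomenon \cite{Z}, see also \cite{BDS}, although no Lavrentiev gap occurs here. Convex integration was used to produce irregular solutions in \cite{MS}, for scalar conductivities in \cite{AFS}, and for the $p$-Laplace equation in \cite{CT}. We use its Baire category form \cite{Ki,DS} and include the proof.

\section{Notation and main results}

\subsection{Notations}
Let $n\ge2$. We order the exponents increasingly and put $p=p_1>1$ and $q=p_n$. Let $m$ be the number of exponents equal to $p$, let $d=n-m$, and write $x=(x',y)\in\RR^m\times\RR^d$. We set
\[
H(\xi)=\sum_{i=1}^n|\xi_i|^{p_i},\qquad \tau=\sum_{i>m}\frac1{p_i},\qquad
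\delta_\La\xi=(\La^{1/p_1}\xi_1,\dots,\La^{1/p_n}\xi_n).
\]
Thus \eqref{C} means $\frac1p+\tau\le1$, and $H(\delta_\La\xi)=\La H(\xi)$. We write $Q=(-1,1)^n$, $Q'=(-1,1)^m$ and $\br{s}=\sqrt{1+s^2}$. The symbols $\na$ and $\dv$ refer to the space variables. The relations $\lesssim$ and $\approx$ hold up to positive constant factors.

Oscillations and pointwise bounds are understood in the essential sense. A function is \emph{discontinuous} at a point if its oscillation over shrinking relative neighborhoods of the point does not tend to zero.

\subsection{Main results}
Let $\Omega\subset\RR^n$ be open and $I=(T_1,T_2]$. We consider
\begin{align}\label{eq}
u_t-\dv\mathbf A(z,u,\na u)=0\quad\text{in }\Omega\times I,
\end{align}
where $\mathbf A$ is a Carath\'eodory map such that, for some $\nu,L>0$ and $\mu\ge0$,
\begin{align}\label{str}
\mathbf A(z,u,\xi)\cdot\xi\ge\nu H(\xi)-\mu,\qquad
|\mathbf A_i(z,u,\xi)|\le L\,(H(\xi)+\mu)^{1-1/p_i}.
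\end{align}
We abbreviate $\data=(n,p_1,\dots,p_n,\nu,L)$.

\begin{definition}
A locally bounded function $u\in C(I;L^2_{\rm loc}(\Omega))$ with $H(\na u)\in L^1_{\rm loc}(\Omega\times I)$ is a weak solution to \eqref{eq} if the equation holds in the sense of distributions. It is called stationary if $u$ and $\mathbf A$ do not depend on $t$.
\end{definition}

Stationary weak solutions are thus the locally bounded weak solutions to the elliptic equation. Our first result is the positive one.

\begin{theorem}\label{holder}
Assume \eqref{C} and \eqref{str}, and let $u$ be a weak solution to \eqref{eq}. If $p\ge2$, or if $u$ is stationary, then $u$ is locally H\"older continuous in $\Omega\times I$, with an exponent depending only on $\data$.
\end{theorem}

The counterexamples exist already for equations with one scalar coefficient,
\begin{align}\label{model}
u_t-\dv\big(b\,\mA(\na u)\big)=0,\qquad b\text{ measurable},\quad M^{-1}\le b\le M\ \text{ for some }M>1.
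\end{align}

\begin{definition}\label{mf}
A continuous map $\mA:\RR^n\to\RR^n$ satisfying \eqref{str} is a model field if the following hold.
\begin{itemize}
\item[(a)] On $\mR=\{\xi:\xi_i\ne0\text{ for all }i\}$ the map $\mA$ is $C^1$, and $\mA(\xi)\cdot\xi>0$ and $D\mA(\xi)\zeta\cdot\zeta>0$ for all $\zeta\ne0$.
\item[(b)] As $\La\to\infty$, the maps $\mA^\La(\xi)=\La^{-1}\delta_\La\mA(\delta_\La\xi)$ converge locally uniformly to a strictly monotone map $\mA^\infty$.
\end{itemize}
\end{definition}

The field in \eqref{an} is a model field with $\mA^\La=\mA$. The nondegenerate field $(\br{\xi_i}^{p_i-2}\xi_i)_i$ is a model field with the same limit. The field in \eqref{dp} is a model field with $p_i=q$ for $i>m$ and $\mA^\infty(\xi',\xi'')=(|\xi'|^{p-2}\xi',|\xi''|^{q-2}\xi'')$.

\begin{theorem}\label{counter}
Let $\mA$ be a model field.
\begin{itemize}
\item[(i)] If \eqref{C} fails, there exist $b=b(x)$ and a bounded stationary weak solution to \eqref{model} in $Q$ which is discontinuous at the origin.
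\item[(ii)] If $p<2$ and $p<q$, there exist $b=b(x,t)$ and a bounded weak solution to \eqref{model} in $Q\times(-1,0]$ which is discontinuous at $(0,0)$. For every $\ep>0$ it is continuous, with bounded gradient, in $Q\times(-1,-\ep)$.
\end{itemize}
\end{theorem}

Together with the known isotropic case, the two theorems give a complete classification.

\begin{corollary}\label{class}
Let $\mA$ be a model field.
\begin{itemize}
\item[(i)] All stationary weak solutions to all equations \eqref{model} are continuous if and only if \eqref{C} holds.
\item[(ii)] All weak solutions to all equations \eqref{model} are continuous if and only if either $p=q$, or $p\ge2$ and \eqref{C} holds.
\end{itemize}
In these cases the solutions are locally H\"older continuous. For \eqref{dp}, the condition in (ii) is $p\ge2$ and $q\ge dp/(p-1)$.
\end{corollary}

\begin{remark}
Let $q>2$. For the exponents $(2,\dots,2,q)$ of the examples in \cite{G,M}, bounded solutions are H\"older continuous for all $q$ and $n$. For $(2,q,q)$ in $\RR^3$ this is true if and only if $q\ge4$.

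The constant $M$ in Theorem~\ref{counter} depends on the exponents, as it must by \cite{DGV16}. When \eqref{C} fails, a continuity theorem cannot allow arbitrary measurable coefficients in all directions. The equations of \cite{CSV}, for example, have constant coefficients in the quadratic directions.
\end{remark}

\section{Energy and trace estimates}

\subsection{Energy estimates}
If $u$ is a weak solution, then $\pm u+\text{const}$ solves an equation with the same structure constants. For $k,\La>0$ the function
\begin{align}\label{scal}
k^{-1}u\big(x_0+k\,\delta_\La^{-1}x,\ t_0+k^2\La^{-1}t\big)
\end{align}
has gradient $\delta_\La^{-1}\na u$ and flux $\La^{-1}\delta_\La\mathbf A$. It therefore solves an equation satisfying \eqref{str} with constants $\nu$, $L$ and $\mu/\La$.

Let $v=(k-u)_+$, let $[s_1,s_2]\subset I$, and let $0\le\zeta\le1$ be a Lipschitz function with compact support in the space variables. Young's inequality and \eqref{str} give, on $\{v>0\}$,
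\[
|\mathbf A_i|\,v\,\zeta^{q-1}|\pa_i\zeta|\le\ep\,(H(\na v)+\mu)\zeta^q+c_\ep v^{p_i}|\pa_i\zeta|^{p_i}.
\]
Since $\mathbf A_i\in L^{p_i/(p_i-1)}_{\rm loc}$, mollification and Steklov averaging allow us to test with $-v\zeta^q$. We obtain, with $c=c(\data)$,
\begin{align}\label{cac}
\begin{split}
&\sup_{s_1\le t\le s_2}\int v^2\zeta^q\,dx+\int_{s_1}^{s_2}\!\!\int H(\na v)\zeta^q\,dx\,dt
\le c\int (v^2\zeta^q)(x,s_1)\,dx\\
&\qquad+c\int_{s_1}^{s_2}\!\!\int\Big(\sum_iv^{p_i}|\pa_i\zeta|^{p_i}+v^2|\zeta_t|+\mu\chi_{\{v\zeta>0\}}\Big)dx\,dt.
\end{split}
\end{align}

The next lemma converts information at a single time into a pointwise bound. It holds for all exponents.

\begin{lemma}\label{dg}
There exist $\theta_0,\ep_0\in(0,1)$, depending on $\data$, with the following property. Let $\mu\le1$ and $0<\theta\le\theta_0$, and let $u\ge0$ be a weak solution in a cylinder containing $Q\times[0,\theta]$.
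\begin{itemize}
\item[(a)] If $u(\cdot,0)\ge1$ in $Q$, then $u\ge\frac12$ in $\frac12Q\times(0,\theta]$.
\item[(b)] If $|\{u(\cdot,0)<1\}\cap Q|\le\ep_0|Q|$ and $\theta\ge\theta_0/2$, then $u\ge\frac14$ in $\frac14Q\times(\theta/2,\theta]$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ep=|\{u(\cdot,0)<1\}\cap Q|$ and $Y(r,s)=|\{u<r\}\cap(rQ\times(s,\theta))|$. Let $\frac14\le r'<r\le1$, $h=r-r'$ and $v=(r-u)_+\le1$. Take $\zeta$ supported in $rQ$, equal to $1$ on $r'Q\times(s',\theta)$, with $|\na\zeta|\le c/h$. We use two choices of the time dependence.
\begin{itemize}
\item Either $s=s'=0$ and $\zeta_t=0$. Then we set $B=h^{-q}Y(r,0)+\ep$.
\item Or $s<s'$, $\zeta(\cdot,s)=0$ and $|\zeta_t|\le(s'-s)^{-1}$. Then we set $B=(h^{-q}+(s'-s)^{-1})Y(r,s)$.
\end{itemize}
Since $|\na v|\le H(\na v)+n\chi_{\{v>0\}}$, estimate \eqref{cac} shows that $f=v^2\zeta^q$ satisfies
\[
\sup_{s\le t\le\theta}\int f\,dx+\int_s^\theta\!\!\int|\na f|\,dx\,dt\le cB.
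\]
The inequalities of H\"older and Sobolev give $\int f^{1+1/n}dx\le c(\int f\,dx)^{1/n}\int|\na f|\,dx$. Moreover $f\ge h^2$ on the set defining $Y(r',s')$. Hence
\[
Y(r',s')\le c\,h^{-2-2/n}B^{1+1/n}.
\]

With the first choice and $r_j=\frac12+2^{-j-1}$, we get $Y(r_j,0)\le y_j(\ep)$, where
\[
y_0=2^n\theta_0,\qquad y_{j+1}=c_1^{j+1}(y_j+\ep)^{1+1/n},\qquad c_1=c_1(\data)>1.
\]
We fix $\theta_0$ so small that $y_j(0)\to0$, by the usual fast geometric convergence. This proves (a).

Next use the second choice with $r_j=\frac14+2^{-j-2}$ and $s_j=\frac\theta2(1-2^{-j})$, where $\theta\ge\theta_0/2$. The same iteration gives $Y(\frac14,\frac\theta2)=0$, provided that $Y(\frac12,0)\le\ep_1$ for a certain $\ep_1(\data)>0$. Choose $j$ with $y_j(0)<\ep_1$. As $y_j$ is continuous and increasing in $\ep$, there is $\ep_0$ such that $Y(\frac12,0)\le y_j(\ep)\le\ep_1$ whenever $\ep\le\ep_0|Q|$. This proves (b).
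\end{proof}

\subsection{Trace estimates}
In this subsection we assume \eqref{C}, so that $\tau<1$, and no equation is involved. Constants may depend on $n$ and the exponents. Let $\mW$ be the set of weakly differentiable $v:Q\to[0,1]$ with $H(\na v)\in L^1(Q)$. For $0<\rho\le1$ put
\[
D_\rho=\prod_{i>m}(-\rho^{1/p_i},\rho^{1/p_i}),\qquad
v_\rho(x')=\fint_{D_\rho}v(x',y)\,dy,\qquad
E_\rho(v)=\int_{Q'\times D_\rho}H(\na v)\,dx.
\]
Note that $|D_\rho|=2^d\rho^\tau$. If $d=0$, we regard $D_\rho$ as a point of mass one, and the trace defined below is $v$ itself.

\begin{lemma}\label{morrey}
For $v\in\mW$ and $0<\rho\le1$,
\begin{align}\label{mor}
\int_{Q'}\Big(\osc_{D_\rho}v(x',\cdot)\Big)^qdx'\le c\rho^{1-\tau}E_\rho(v),\qquad
\int_{Q'}|\na v_\rho|^p\,dx'\le c\rho^{-\tau}E_\rho(v).
\end{align}
In particular, the essential limit $\tr v(x')=\lim_{y\to0}v(x',y)$ exists for a.e. $x'\in Q'$.
\end{lemma}

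\begin{proof}
The second estimate is Jensen's inequality. For the first, fix $x'$ such that $f=v(x',\cdot)$ is weakly differentiable and $e=\int_{D_\rho}H(\na v(x',y))\,dy$ is finite. For $y\in D_\rho$ and $r\le2^q\rho$, the rectangle $P_r=(y+D_r)\cap D_\rho$ has sides comparable to $r^{1/p_i}$. It equals $D_\rho$ when $r=2^q\rho$. Poincar\'e's inequality gives
\[
\fint_{P_r}|f-f_{P_r}|\le c\sum_{i>m}r^{1/p_i}\Big(\fint_{P_r}|\pa_if|^{p_i}\Big)^{1/p_i}
\le c\sum_{i>m}(r^{1-\tau}e)^{1/p_i}.
\]
Summing over $r=2^{q-j}\rho$, $j\ge0$, at Lebesgue points $y$, we obtain $\osc_{D_\rho}f\le c\sum_{i>m}(\rho^{1-\tau}e)^{1/p_i}$. Since the oscillation is also at most one, its $q$-th power is at most $c\rho^{1-\tau}e$. Integration in $x'$ gives \eqref{mor}. The oscillation is monotone in $\rho$, so it tends to zero for a.e. $x'$.
\end{proof}

The following lemma says that traces cannot jump. It is the only place where the full strength of \eqref{C} is used.

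\begin{lemma}\label{ivl}
For all $B,\ep>0$ there is $\delta>0$ such that every $v\in\mW$ with
\[
\fint_QH(\na v)\,dx\le B,\qquad|\{\tr v=1\}|\ge\tfrac12|Q'|,\qquad|\{0<\tr v<1\}|\le\delta|Q'|
\]
satisfies $|\{\tr v=0\}|\le\ep|Q'|$.
\end{lemma}

\begin{proof}
Suppose that $v^j$ violates the assertion with $\delta=1/j$. A subsequence converges in $L^1(Q)$ to some $v\in\mW$. By \eqref{mor}, $\|\tr v^j-v^j_\rho\|_{L^q(Q')}^q\le cB\rho^{1-\tau}$ for all $j$, and the same holds for $v$. Hence $\tr v^j\to\tr v$ in $L^1(Q')$. It follows that $\tr v=\chi_G$ for a set $G$ with $\frac12|Q'|\le|G|\le(1-\ep)|Q'|$.

The functions $g_\rho=\min\{(3v_\rho-1)_+,1\}$ converge to $\chi_G$ in $L^1(Q')$ as $\rho\to0$. Their gradients vanish outside $\{\frac13<v_\rho<\frac23\}$. On this set $\osc_{D_\rho}v(x',\cdot)\ge\frac13$. Thus H\"older's inequality and \eqref{mor} yield
\[
\int_{Q'}|\na g_\rho|\,dx'\le c\big(\rho^{-\tau}E_\rho(v)\big)^{\frac1p}\big(\rho^{1-\tau}E_\rho(v)\big)^{1-\frac1p}
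=c\,\rho^{1-\frac1p-\tau}E_\rho(v).
\]
The right-hand side tends to zero if \eqref{C} is strict. It also does so in the case of equality, since then $d\ge1$ and $E_\rho(v)\to0$. So $\chi_G$ is constant, a contradiction.
\end{proof}

For $0<k\le1$ we define the intrinsic box at level $k$ and the normalized energy by
\[
R_k=Q'\times\prod_{i>m}\big(-k^{1-p/p_i},k^{1-p/p_i}\big),\qquad
\mE_k(v)=k^{-p}\fint_{R_k}H(\na\min\{v,k\})\,dx.
\]
The scaling \eqref{scal} with $\La=k^p$ maps $Q$ onto $R_k$ and has time unit $k^{2-p}$.

\begin{lemma}\label{slice}
For all $B,\ep>0$ there exist $j_*\in\mathbb N$ and $k_*\in(0,2^{-j_*})$ with the following property. If $v\in\mW$ and
\[
\frac1{j_*}\sum_{j=1}^{j_*}\big(\mE_{2^{-j}}(v)+\mE_{2^{-j}}(1-v)\big)\le B,
\]
then $|\{w<k\}\cap R_k|\le\ep|R_k|$ for some $k\in[k_*,1]$ and some $w\in\{v,1-v\}$.
\end{lemma}

\begin{proof}
Take $\delta$ from Lemma~\ref{ivl} for the parameters $2^{q+1}B$ and $\ep/2$, and fix $j_*\ge2/\delta$. Choose $w$ so that $\tr w\ge\frac12$ on at least half of $Q'$. At least $j_*/2$ of the indices satisfy $\mE_{2^{-j}}(w)\le2B$. The sets $\{2^{-j-1}<\tr w<2^{-j}\}$ are disjoint, so for one of these indices the corresponding set has measure at most $\delta|Q'|$. For this $j$ put $l=2^{-j}$ and
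\[
\tilde w(x)=l^{-1}\min\{w(l\,\delta_{l^p}^{-1}x),l\}.
\]
Then $\tilde w\in\mW$, $\fint_QH(\na\tilde w)\,dx\le2B$ and $\tr\tilde w=\min\{l^{-1}\tr w,1\}$. Lemma~\ref{ivl}, applied to $(2\tilde w-1)_+$, gives $|\{\tr\tilde w\le\frac12\}|\le\frac\ep2|Q'|$.

By \eqref{mor} there is $\rho=\rho(B,\ep)$ such that $\osc_{D_\rho}\tilde w(x',\cdot)\le\frac14$ outside a set of measure at most $\frac\ep2|Q'|$. So $\tilde w(x',\cdot)\ge\frac14$ in $D_\rho$ for all $x'$ outside a set of measure at most $\ep|Q'|$. Since $p_i>p$ for $i>m$, there is $\sigma=\sigma(\rho)\in(0,\frac14]$ with $R_\sigma\subset Q'\times D_\rho$. Then $|\{\tilde w<\sigma\}\cap R_\sigma|\le\ep|R_\sigma|$. Scaling back gives the assertion with $k=\sigma l$ and $k_*=\sigma2^{-j_*}$.
\end{proof}

\section{The proof of Theorem~\ref{holder}}

\subsection{Reduction of the oscillation}

\begin{proposition}\label{red}
Under the assumptions of Theorem~\ref{holder} there exist $T>0$ and $\eta\in(0,1)$, depending on $\data$, with the following property. If $\mu\le\eta$ and $0\le u\le1$ is a weak solution in $2Q\times(-2T,0]$, then
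\[
\osc_{\eta Q\times(-\eta,0]}u\le1-\eta.
\]
\end{proposition}

\begin{proof}
Let $\theta_0$ and $\ep_0$ be as in Lemma~\ref{dg}. Suppose that $0<k\le1$, $T\ge\theta_0k^{2-p}$ and $\mu\le k^p$. We apply \eqref{cac} to $u$ and $1-u$. The cut-off function is supported in $2R_k\times(-2T,0]$, equals $1$ on $R_k\times(-T,0]$, and satisfies $|\pa_i\zeta|\le2k^{p/p_i-1}$ and $|\zeta_t|\le2/T$. Each term in the last integrand of \eqref{cac} is then at most $ck^p$. Therefore
\begin{align}\label{avg}
\fint_{-T}^{-T/2}\big(\mE_k(u(\cdot,t))+\mE_k(1-u(\cdot,t))\big)\,dt\le B,
\end{align}
where $B=B(\data)$ does not depend on $k$ or $T$. Let $j_*$ and $k_*$ be given by Lemma~\ref{slice} for $B$ and $\ep_0$.

We claim that there is $l=l(\data)\in(0,k_*]$ such that, if $\mu\le l^p$, then after possibly replacing $u$ by $1-u$,
\begin{align}\label{goal}
u\ge l/8\quad\text{in }\tfrac18R_l\times(-\theta_0/4,0].
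\end{align}
The proposition then follows with $\eta=\min\{l^p/8,\theta_0/4\}$.

\textit{Case 1: $u$ is stationary.} Then $u$ is a solution for all times, so the integrand in \eqref{avg} is at most $B$ for every $k\in[k_*,1]$. Lemma~\ref{slice} and Lemma~\ref{dg}(b), scaled with $\La=k^p$, give $u\ge k/4$ in $\frac14R_k$ for some $k\ge k_*$. We take $l=k_*$ and $T=1$.

In the remaining cases $p\ge2$, and we take $T=\theta_0k_*^{2-p}$. Then \eqref{avg} holds for all $k\in[k_*,1]$. Averaging it over $k=2^{-j}$, $1\le j\le j_*$, we find $t_0\in(-T,-T/2)$ such that Lemma~\ref{slice} applies to $u(\cdot,t_0)$. We may thus assume that
\begin{align}\label{start}
|\{u(\cdot,t_0)<k\}\cap R_k|\le\ep_0|R_k|\quad\text{for some }k\in[k_*,1].
\end{align}

\textit{Case 2: $p=2$.} Here $T=\theta_0$. Lemma~\ref{dg}(b), scaled with $\La=k^2$ and used with $\theta=-t_0$, gives $u\ge k/4$ in $\frac14R_k\times(t_0/2,0]$. This implies \eqref{goal} with $l=k_*$.

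\textit{Case 3: $p>2$.} Put $t_1=t_0+\frac12\theta_0k^{2-p}$, and note that $t_1<0$. By \eqref{start} and Lemma~\ref{dg}(b) with $\theta=\theta_0/2$,
\[
u\ge k/4\quad\text{in }\tfrac14R_k\times\big(t_1-\tfrac14\theta_0k^{2-p},t_1\big].
\]
By continuity in $L^2$, this holds at the time $t_1$ as well. Choose $l\le k_*$ with $\theta_0l^{2-p}\ge16T$. The scaling \eqref{scal} with the parameters $l/4$ and $\La=l^p$ maps $Q$ onto $\frac14R_l\subset\frac14R_k$ and has time unit $l^{2-p}/16$. So Lemma~\ref{dg}(a) gives $u\ge l/8$ in $\frac18R_l\times(t_1,0]$. Since $k^{2-p}\ge1$, the two lower bounds imply \eqref{goal}.
\end{proof}

\subsection{Final proof of the H\"older estimate}
Let $\mathcal K$ be a compact subset of $\Omega\times I$, and let $\omega_0>0$ bound the oscillation of $u$ in a relative neighborhood $\mathcal N$ of $\mathcal K$. Fix $N=N(\data)>1$ with $2N^{-1/q}\le\eta$ and $2T/N\le\eta$. For $z_0=(x_0,t_0)\in\mathcal K$ put $\omega_j=(1-\eta)^j\omega_0$, $\La_j=N^j\La_0$ and
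\[
G_j=\big(x_0+2\omega_j\delta_{\La_j}^{-1}Q\big)\times\big(t_0-2T\omega_j^2\La_j^{-1},t_0\big].
\]
Here $\La_0>\mu/\eta$ is so large that $G_0\subset\mathcal N$ for all $z_0\in\mathcal K$.

Suppose that $\osc_{G_j}u\le\omega_j$. The scaling \eqref{scal} with the parameters $\omega_j$ and $\La_j$ turns $u-\inf_{G_j}u$ into a function satisfying the assumptions of Proposition~\ref{red}. In the new variables $G_{j+1}$ is contained in $\eta Q\times(-\eta,0]$. Hence $\osc_{G_{j+1}}u\le\omega_{j+1}$, and by induction $\osc_{G_j}u\le\omega_j$ for all $j$. The sides of $G_j$ decrease geometrically, with ratios depending only on $\data$, uniformly in $z_0\in\mathcal K$. This proves Theorem~\ref{holder}.

\section{The proof of Theorem~\ref{counter}}

We treat both parts together. In the stationary case $O=Q$ and time derivatives are read as zero. In the parabolic case $O=Q\times(-1,0)$.

\subsection{Balanced pairs}
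We first solve a relaxed problem, in which the flux is only required to have the right size.

\begin{definition}
A bounded function $v$ with weak gradient $\na v$ and a field $V$ on $O$ form a balanced pair if $v_t=\dv V$ in the sense of distributions, $\la=\pa_1v\in L^p(O)$, and there is an open set $O_0\subset O$ of full measure on which $\na v$ and $V$ are continuous, $\la>0$, and
\begin{align}\label{bal}
|\pa_iv|\lesssim\la^{p/p_i},\qquad|V_i|\lesssim\la^{p-p/p_i},\qquad V\cdot\na v\gtrsim\la^p.
\end{align}
\end{definition}

In both constructions we write $s=x_1$ and use, for a suitable $\gamma>0$, the bounded odd function
\[
U(a)=\int_0^a\br{r}^{-1-\gamma}\,dr.
\]

\begin{lemma}\label{pair1}
If \eqref{C} fails, there is a stationary balanced pair with $v$ discontinuous at the origin.
\end{lemma}

\begin{proof}
Note that $d\ge1$. The pair will not depend on $x_2,\dots,x_m$, and $V_2=\dots=V_m=0$. We therefore work in the variables $(s,y)\in\RR\times\RR^d$, and the index $i$ runs over the components of $y$. Put
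\[
e_i=\frac p{p_i}\in(0,1),\qquad\vartheta=1-p+\sum_ie_i,\qquad\gamma=\frac{\vartheta}{d-\vartheta}.
\]
The failure of \eqref{C} means exactly that $\vartheta>0$. Also $d-\vartheta=p-1+\sum_i(1-e_i)>0$, so $\gamma>0$. For $s\in\RR$ and $\ell>0$ define
\[
S=\sqrt{s^2+\ell^2},\qquad k=(\ell/S)^\gamma,\qquad r_i(s,\ell)=k^{1-e_i}S^{e_i}.
\]
Then
\begin{align}\label{ids}
\frac k{r_i}=\Big(\frac kS\Big)^{e_i},\qquad
\Big(\frac kS\Big)^{p-1}\prod_ir_i=k^{d-\vartheta}S^\vartheta=\ell^\vartheta.
\end{align}
The logarithmic derivatives of $r_i$ are
\[
\alpha_i:=\pa_s\log r_i=\big(e_i-\gamma(1-e_i)\big)\frac s{S^2},\qquad
\beta_i:=\ell\,\pa_\ell\log r_i=\gamma(1-e_i)\frac{s^2}{S^2}+e_i\frac{\ell^2}{S^2}.
\]
Thus $|\alpha_i|\lesssim1/S$, $\beta_i\approx1$ and $s\alpha_i+\beta_i=e_i$.

For fixed $s$, each $r_i$ increases from $0$ to $\infty$ with $\ell$. So the equation $\sum_iy_i^2/r_i(s,\ell)^2=1$ defines a smooth function $\ell=\ell(s,y)$ on $\{y\ne0\}$. It is bounded on bounded sets, and $\ell\to0$ as $y\to0$, locally uniformly in $s$. Put
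\[
\omega_i=y_i/r_i,\qquad\bar\beta=\sum_i\omega_i^2\beta_i\approx1,\qquad\bar e=\sum_i\omega_i^2e_i\approx1.
\]
Then $(s,\ell,\omega)\in\RR\times(0,\infty)\times\mathbb S^{d-1}$ are coordinates on $\{y\ne0\}$. Differentiation gives
\begin{align}\label{coord}
\pa_{y_i}\log\ell=\frac{\omega_i}{\bar\beta r_i},\qquad
s\,\pa_s\log\ell=1-\frac{\bar e}{\bar\beta},\qquad
ds\,dy=\bar\beta\Big(\prod_ir_i\Big)\,ds\,\frac{d\ell}\ell\,d\omega,
\end{align}
where $d\omega$ is the counting measure if $d=1$. We define
\[
v=U(s/\ell),\qquad V=\frac1{\bar\beta}\Big(\frac kS\Big)^{p-1}\big(1,(\alpha_iy_i)_i\big).
\]

Since $U'(s/\ell)=k\ell/S$, we obtain from \eqref{ids} and \eqref{coord} that
\[
\la=\pa_sv=\frac{\bar e}{\bar\beta}\,\frac kS\approx\frac kS,\qquad
|\pa_{y_i}v|\lesssim\frac k{r_i}\approx\la^{e_i},\qquad
|V_1|\approx\la^{p-1},\qquad
|V_{y_i}|\lesssim\la^{p-1}\frac{r_i}S\approx\la^{p-e_i}.
\]
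The vector $(1,(\alpha_iy_i)_i)$ is the velocity of the curve $\Gamma_{\ell,\omega}(s)=(s,(\omega_ir_i(s,\ell))_i)$. Along this curve $\ell$ is constant, so $v$ has derivative $k/S$. Hence $V\cdot\na v=\bar\beta^{-1}(k/S)^p\approx\la^p$, and \eqref{bal} holds on $\{y\ne0\}$.

By \eqref{ids} and \eqref{coord}, for every $\ell_0<\infty$,
\[
\int_{\{\ell<\ell_0\}}\la^p\,ds\,dy\approx\int_0^{\ell_0}\ell^{\vartheta-1}\int_\RR\frac kS\,ds\,d\ell
=2U(\infty)\int_0^{\ell_0}\ell^{\vartheta-1}\,d\ell<\infty.
\]
In particular $V$ is locally integrable. For $\varphi\in C_0^\infty(\RR^{1+d})$ the same change of variables gives
\[
\int V\cdot\na\varphi\,ds\,dy=\int_{\mathbb S^{d-1}}\int_0^\infty\ell^{\vartheta-1}\int_\RR\frac d{ds}\varphi(\Gamma_{\ell,\omega}(s))\,ds\,d\ell\,d\omega=0.
\]
Finally, $v$ extends continuously to the half-lines $\{y=0,\ \pm s>0\}$, with the values $\pm U(\infty)$. Its classical gradient is locally integrable. So $v$ is locally absolutely continuous on almost every line parallel to a coordinate axis, and the classical gradient is the weak one. The oscillation of $v$ in every neighborhood of the origin is $2U(\infty)$.
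\end{proof}

\begin{lemma}\label{pair2}
If $p<2$ and $p<q$, there is a parabolic balanced pair such that $v$ is $C^1$ for $t<0$, $\la\lesssim|t|^{-1/p}$, $v\in C([-1,0];L^2(Q))$, and $v$ is discontinuous at $(0,0)$.
\end{lemma}

\begin{proof}
The pair will depend only on $s=x_1$, $x_n$ and $t<0$, and only $V_1$ and $V_n$ will be nonzero. In this proof we write $y=x_n$. Put
\[
\kappa=\frac qp\in(1,q),\qquad\gamma=\frac1{\kappa-1},\qquad\beta=\gamma\Big(1-\frac2q\Big).
\]
Then $1+\gamma=\gamma\kappa$. The assumption $p<2$ enters through the inequality
\[
\beta\kappa=\frac{q-2}{q-p}<1.
\]
We shall describe the level set $\{v=U(a)\}$ as a graph $s=X(a,y,t)$. As functions of $(a,y,t)$, define
\[
\rho=|t|^{1/q}\br a^{-\beta},\qquad R=\rho\br a^\gamma=|t|^{1/q}\br a^{2\gamma/q},\qquad\eta=y/\rho,\qquad D=R\br\eta.
\]

\textit{Step 1: the profile.} The function
\[
f(\eta)=(\kappa-q)\br\eta^{\kappa-q}\Big(\frac{2\gamma}q+\beta\frac{\eta^2}{\br\eta^2}\Big)
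\]
is smooth, even and bounded. Choose an odd $\psi\in C_0^\infty(\RR)$ such that the bounded even function $h=q(f+\psi')$ equals $\kappa$ on $[-1,1]$. For a large constant $B$ let
\[
\Gamma(\eta)=|\eta|^\kappa\Big(B+\int_{|\eta|}^\infty h(r)r^{-\kappa-1}\,dr\Big).
\]
Then $\kappa\Gamma-\eta\Gamma'=h$. On $[-1,1]$ we have $\Gamma=1+B'|\eta|^\kappa$, where $B'-B$ does not depend on $B$. We fix $B$ so large that $B'\ge0$, and that $\Gamma\ge\frac B2|\eta|^\kappa\ge2|\beta|\sup|h|$ for $|\eta|\ge1$. Then $\Gamma\in C^1(\RR)$ and $|\Gamma'|\lesssim\br\eta^{\kappa-1}$. Using $\beta\kappa<1$ when $|\eta|\le1$, we also get
\begin{align}\label{mono}
\Gamma-\theta\beta h\approx\br\eta^\kappa\quad\text{uniformly for }\theta\in[0,1].
\end{align}

\textit{Step 2: the function $v$.} Let $X=a\rho^\kappa\Gamma(\eta)$. By \eqref{mono}, $\gamma(\kappa-1)=1$ and $|t|=R^q\br a^{-2\gamma}$,
\begin{align}\label{X}
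\begin{split}
&X_a=\rho^\kappa\Big(\Gamma-\frac{a^2}{\br a^2}\beta h\Big)\approx(\rho\br\eta)^\kappa,\qquad
|X_y|=|a|\rho^{\kappa-1}|\Gamma'|\lesssim D^{\kappa-1},\\
&-U'(a)X_t=\br a^{-\gamma\kappa}\frac{a\rho^\kappa h}{q|t|}=\frac a{\br a^2}R^{\kappa-q}\,\frac hq.
\end{split}
\end{align}
Moreover $|X|\gtrsim|t|^{1/p}|a|\br a^{-\beta\kappa}\to\infty$ as $|a|\to\infty$. So $s=X(a,y,t)$ defines a $C^1$ function $a(s,y,t)$ on $\RR^2\times(-\infty,0)$, and we set $v=U(a)$. Then
\[
\la=\frac{U'}{X_a}\approx D^{-\kappa},\qquad v_y=-X_y\la,\qquad v_t=-X_t\la.
\]
In particular $|v_y|\lesssim D^{-1}\approx\la^{p/q}$. Since $D\ge|t|^{1/q}$, we have $\la\lesssim|t|^{-1/p}$. Hence
\[
\int_\RR\la^p\,ds\lesssim|t|^{\frac1p-1}\int_\RR\la\,ds=2U(\infty)|t|^{\frac1p-1},
\]
which shows that $\la\in L^p(O)$.

\textit{Step 3: the flux.} Define
\[
\Phi=D^{\kappa-q},\qquad\Psi=\frac a{\br a^2}R^{\kappa-q}\rho\,\psi(\eta),\qquad
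V_n=\frac\Psi{X_a},\qquad V_1=\Phi+X_yV_n.
\]
On the support of $\psi$ we have $D\approx R$. Therefore
\[
|V_n|\lesssim D^{1-q}\approx\la^{p-p/q},\qquad|V_1|\lesssim D^{\kappa-q}\approx\la^{p-1},\qquad V\cdot\na v=\la\Phi\approx\la^p.
\]
This proves \eqref{bal}. In the variables $(a,y,t)$, direct differentiation and \eqref{X} give
\[
\Phi_a+\Psi_y=\frac a{\br a^2}R^{\kappa-q}(f+\psi')=-U'X_t.
\]
Fix $t<0$ and $\varphi\in C_0^\infty(\RR^2)$, and let $\tilde\varphi(a,y)=\varphi(X,y)$. Since $ds=X_a\,da$,
\[
\iint V\cdot\na\varphi\,ds\,dy=\iint(\Phi\tilde\varphi_a+\Psi\tilde\varphi_y)\,da\,dy
=\iint U'X_t\tilde\varphi\,da\,dy=-\iint v_t\varphi\,ds\,dy.
\]
Thus $v_t=\dv V$.

\textit{Step 4: the final time.} For $y\ne0$ we have $X\to Ba|y|^\kappa$ as $t\to0$. As $X$ is increasing in $a$, it follows that $v(s,y,t)\to U(s/(B|y|^\kappa))$. By bounded convergence, $v\in C([-1,0];L^2(Q))$. Finally, $v=\pm U(1)$ at the points $(\pm2^{-\beta\kappa/2}|t|^{1/p},0,t)$, so $v$ is discontinuous at $(0,0)$.
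\end{proof}

\subsection{The lamination hull}
Two points $(\xi_\pm,J_\pm)\in\RR^n\times\RR^n$ are called \emph{compatible} if
\[
(\xi_+-\xi_-)\cdot(J_+-J_-)=0.
\]
A set is \emph{lamination convex} if it contains the segment between any two of its compatible points. The \emph{hull} of a set is the smallest lamination convex set containing it. It lies in the convex hull. For $M>1$ and $\La<\infty$, let $\mU_M^\La$ be the hull of
\[
K_M^\La=\big\{(\xi,b\mA^\La(\xi)):\ \xi\in\mR,\ |\xi|<M,\ M^{-1}<b<M\big\}.
\]

\begin{lemma}\label{hull}
Let $\mA$ be a model field. Every $\mU_M^\La$ is open. Moreover, for every compact set $\Sigma\subset\{(\xi,J):\xi\cdot J>0\}$ there exist $M$ and $\La_0\ge1$ such that $\Sigma\subset\mU_M^\La$ for all $\La\ge\La_0$.
\end{lemma}

\begin{proof}
\textit{Step 1: simple laminates.} Let $A=\mA^\La$, where $\La=\infty$ is allowed. For $\xi,h\in\RR^n$ with $A(\xi\pm h)\cdot h>0$ and for $\sigma>0$, put
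\[
b_\pm=\frac\sigma{A(\xi\pm h)\cdot h},\qquad\mJ=\frac12\big(b_+A(\xi+h)+b_-A(\xi-h)\big).
\]
The points $(\xi\pm h,b_\pm A(\xi\pm h))$ are compatible, and their midpoint is $(\xi,\mJ)$. We call $(h,\sigma)$ \emph{admissible} if in addition $\xi\pm h\in\mR$, $|\xi\pm h|<M$ and $M^{-1}<b_\pm<M$. Let $C_M(A,\xi)$ be the convex hull of the vectors $\mJ$ given by admissible $(h,\sigma)$. Points with the same first component are compatible. Hence
\begin{align}\label{sect}
\{\xi\}\times C_M(\mA^\La,\xi)\subset\mU_M^\La\qquad\text{for }\La<\infty.
\end{align}
An interior point $J$ of $C_M(A,\xi)$ is interior to the convex hull of finitely many of the vectors $\mJ$. These depend continuously on $A$ and $\xi$, and admissibility is an open condition. So we have the following stability property: $\tilde J\in C_M(\tilde A,\tilde\xi)$ whenever $(\tilde\xi,\tilde J)$ is close to $(\xi,J)$ and $\tilde A$ is uniformly close to $A$ on the ball of radius $M$.

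\textit{Step 2: openness.} Let $\La<\infty$ and $(\xi,bA(\xi))\in K_M^\La$. We show that $bA(\xi)$ is interior to $C_M(A,\xi)$. By the separation theorem it suffices to find, for each $\zeta\ne0$, an admissible $(h,\sigma)$ with $\zeta\cdot\mJ>b\,\zeta\cdot A(\xi)$. The map $A$ inherits property (a) of Definition~\ref{mf}, so $a=A(\xi)\cdot\xi$ and $g=DA(\xi)\zeta\cdot\zeta$ are positive.

If $\zeta\cdot A(\xi)\ne0$, choose $b'\in(M^{-1},M)$ with $(b'-b)\zeta\cdot A(\xi)>0$, and take $h=\ep\xi$ and $\sigma=\ep ab'$. As $\ep\to0^+$ we have $b_\pm\to b'$ and $\mJ\to b'A(\xi)$, which suffices.

If $\zeta\cdot A(\xi)=0$, take $h=\ep^2\xi-\ep c\zeta$ and $\sigma=\ep^2ab$, where $c>0$. Then
\[
A(\xi\pm h)\cdot h=\ep^2(a\pm c^2g)+o(\ep^2),\qquad A(\xi\pm h)\cdot\zeta=\mp\ep cg+o(\ep).
\]
So $b_\pm\to ab/(a\pm c^2g)$, and these limits lie in $(M^{-1},M)$ if $c$ is fixed small enough. For small $\ep$ we obtain $2\zeta\cdot\mJ=\ep cg(b_--b_+)+o(\ep)>0$, as required.

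By stability and \eqref{sect}, the interior of $\mU_M^\La$ contains $K_M^\La$. Compatibility is invariant under translations, so this interior is lamination convex. It therefore equals $\mU_M^\La$.

\textit{Step 3: the size of the hull.} Let $A=\mA^\infty$. This map is continuous and strictly monotone, and it satisfies \eqref{str} with $\mu=0$. Hence it is a homeomorphism of $\RR^n$ with $A(0)=0$.

Let $\xi\cdot J>0$, and assume first that $J$ is not a multiple of $A(\xi)$. Put $h(r)=\xi-A^{-1}(rJ)$ for $r\ge0$, and note that $h(r)\ne0$. The function $r\mapsto J\cdot h(r)$ is continuous, strictly decreasing, and positive at $r=0$. It is negative for large $r$, because \eqref{str} gives $A(\zeta)\cdot(\xi-\zeta)<0$ for large $|\zeta|$. Let $r_0>0$ be its zero and put $h_0=h(r_0)$. By strict monotonicity,
\[
A(\xi-h_0)=r_0J,\qquad 0=A(\xi-h_0)\cdot h_0<A(\xi+h_0)\cdot h_0.
\]
For $r<r_0$ close to $r_0$, both numbers $A(\xi\pm h(r))\cdot h(r)$ are positive. Since $\mR$ is open and dense, there are $h_j\to h_0$ with $A(\xi\pm h_j)\cdot h_j>0$ and $\xi\pm h_j\in\mR$. Take $\sigma_j=2r_0^{-1}A(\xi-h_j)\cdot h_j$. Each $(h_j,\sigma_j)$ is admissible for some $M$. Along this sequence $b_-=2/r_0$ and $b_+\to0$, so $\mJ\to J$.

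Thus the closure of the convex set $\bigcup_MC_M(A,\xi)$ contains the open half-space $\{J:\xi\cdot J>0\}$. A convex set in $\RR^n$ and its closure have the same interior, and the union is increasing in $M$. So every $J$ in this half-space is interior to some $C_M(A,\xi)$. By stability, Definition~\ref{mf}(b) and \eqref{sect}, a fixed neighborhood of $(\xi,J)$ lies in $\mU_M^\La$ for all large $\La$. Finitely many such neighborhoods cover $\Sigma$.
\end{proof}

\subsection{Convex integration}
A \emph{cube of radius $r$} is a translate of $rQ$ in the stationary case, and of $rQ\times(-r^2,r^2)$ in the parabolic case.

\begin{lemma}\label{ci}
Let $K\subset\RR^n\times\RR^n$ be a bounded set whose hull $\mU$ is open. Let $C$ be a cube and let $Z_0:C\to\mU$ be continuous. Then there exist a continuous function $\phi$ and a field $W$, defined on the whole space and vanishing outside $C$, such that $\na\phi$ and $W$ are bounded, $\phi_t=\dv W$ in the sense of distributions, and
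\[
Z_0+(\na\phi,W)\in\overline K\quad\text{a.e. in }C.
\]
\end{lemma}

\begin{proof}
A \emph{perturbation} on a cube is a map $Y=(\na\phi,W)$, where $\phi$ and $W$ are smooth with compact support in the cube and $\phi_t=\dv W$. It has mean zero, because $\int W_i=-\int x_i\phi_t=0$. Perturbations are transferred between cubes by translations and by the scaling $r\phi(x/r,t/r^2)$, $W(x/r,t/r^2)$. Fix a cube $C_1$ and define, for $Z\in\mU$,
\[
g(Z)=\inf\Big\{\fint_{C_1}\dist(Z+Y,K):\ Y\text{ is a perturbation on }C_1,\ Z+Y\in\mU\text{ everywhere}\Big\}.
\]
The function $g$ is bounded and vanishes on $K$. It is upper semicontinuous, since the range of each $Z+Y$ is compact and $\mU$ is open.

\textit{Step 1.} Let $Z$ be a continuous map from a cube $C'$ to $\mU$, and let $\ep>0$. We claim that there are perturbations $Y_j$ on $C'$ such that
\begin{align}\label{paste}
Y_j\rightharpoonup0\text{ in }L^2,\qquad Z+Y_j\in\mU,\qquad\int_{C'}\dist(Z+Y_j,K)\le\int_{C'}g(Z)+\ep.
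\end{align}
Let $\ep'>0$. At a Lebesgue point $z$ of $g\circ Z$, choose a nearly optimal perturbation for $Z(z)$. On each sufficiently small cube $C''$ centered at $z$, its rescaled copy $Y$ satisfies $Z+Y\in\mU$ and $\fint_{C''}\dist(Z+Y,K)\le\fint_{C''}g(Z)+\ep'$. By Vitali's theorem, finitely many disjoint cubes of this kind, with radii below $1/j$, cover $C'$ up to a set of measure less than $\ep'$. Let $Y_j$ be the sum of the corresponding copies. These maps are uniformly bounded and have mean zero on each small cube, so $Y_j\rightharpoonup0$. For small $\ep'$ we obtain \eqref{paste}.

In particular, $g(Z)\le\fint_{C_1}g(Z+Y)$ for every $Z\in\mU$ and every $Y$ as in the definition of $g(Z)$.

\textit{Step 2.} We show that $g=0$ on $\mU$. It suffices to prove that $\{g=0\}$ is lamination convex. Let $Z_\pm$ be compatible zeros of $g$, let $Z_+-Z_-=(\xi,J)$, and let $Z=\theta Z_++(1-\theta)Z_-$ with $0<\theta<1$. Since $\xi\cdot J=0$ and $n\ge2$, there is a unit vector $e$ with $\xi\in\RR e$ and $J\cdot e=0$.

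Choose a smooth periodic function $h$ such that $h''$ takes values in $[-\theta,1-\theta]$ and equals $-\theta$ or $1-\theta$ outside a small fraction of each period. Choose $\chi\in C_0^\infty(C_1;[0,1])$ equal to $1$ on an open set of nearly full measure. Put
\[
\psi=N^{-2}\chi\,h(Ne\cdot x),\qquad\phi=\pa_\xi\psi,\qquad W=\psi_t\,\xi+(\pa_e^2\psi)J-(\pa_J\pa_e\psi)\,e,
\]
where $\pa_\xi=\xi\cdot\na$, and likewise for $e$ and $J$. Then $\dv W=\pa_\xi\psi_t=\phi_t$, and
\[
Y=(\na\phi,W)=\chi\,h''(Ne\cdot x)\,(\xi,J)+O(1/N).
\]
The error term vanishes where $\chi$ is locally constant. The segment $[Z_-,Z_+]$ is a compact subset of $\mU$. So for large $N$ the map $Z+Y$ takes values in $\mU$, and it equals $Z_+$ or $Z_-$ outside a set of arbitrarily small measure. Step 1 now gives $g(Z)=0$.

\textit{Step 3.} Let $\mathcal X_0$ be the set of perturbations $Y$ on $C$ with $Z_0+Y\in\mU$ everywhere, and let $\mathcal X$ be its weak closure in $L^2(C)$. With the weak topology, $\mathcal X$ is a nonempty compact metrizable space. The inclusion of $\mathcal X$ into $L^2(C)$, equipped with the norm topology, is a pointwise limit of continuous maps, namely of finite rank projections. By Baire's theorem it has a point of continuity $Y$.

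By \eqref{paste}, Step 2 and a diagonal argument, there are $Y_j\in\mathcal X_0$ with $Y_j\rightharpoonup Y$ and $\int_C\dist(Z_0+Y_j,K)\to0$. The convergence is strong by the choice of $Y$. Hence $Z_0+Y\in\overline K$ a.e.

The potentials of the $Y_j$ are uniformly bounded. Passing to weak limits gives $Y=(\na\phi,W)$, where $\phi$ and $W$ vanish outside $C$ and $\phi_t=\dv W$. In the stationary case $\phi$ is Lipschitz. In the parabolic case its spatial mollifications satisfy $|\phi-\phi_\ep|\le c\ep$, $|\na\phi_\ep|\le c$ and $|\pa_t\phi_\ep|\le c/\ep$, so $\phi$ is continuous.
\end{proof}

\subsection{Final construction}
Let $(v,V)$ be the pair of Lemma~\ref{pair1} in case (i), and the pair of Lemma~\ref{pair2} in case (ii). We first make its energy density large everywhere. For $N\ge1$ put
\[
\tilde v=v+Nx_1,\qquad\tilde V=V+(c_0N^{p-1},0,\dots,0),\qquad\La=\la^p+N^p\in L^1(O).
\]
Then $\tilde v_t=\dv\tilde V$. By \eqref{bal} and Young's inequality, we can fix $c_0>0$, independent of $N$, such that
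\[
\tilde V\cdot\na\tilde v\ge V\cdot\na v-N|V_1|+c_0N^p\gtrsim\La,\qquad
|\pa_i\tilde v|\lesssim\La^{1/p_i},\qquad|\tilde V_i|\lesssim\La^{1-1/p_i}
\]
on $O_0$, with constants independent of $N$.

For $\La'>0$ let $\mathcal S_{\La'}(\xi,J)=(\delta_{\La'}\xi,\La'\delta_{\La'}^{-1}J)$. This linear map multiplies $\xi\cdot J$ by $\La'$, so it commutes with taking hulls. It sends $(\xi,b\mA^{\La'}(\xi))$ to $(\delta_{\La'}\xi,b\mA(\delta_{\La'}\xi))$. The estimates above provide a compact set $\Sigma\subset\{\xi\cdot J>0\}$, independent of $N$, such that
\[
(\na\tilde v,\tilde V)(z)\in\mathcal S_{\La'}\Sigma\qquad\text{whenever }z\in O_0\text{ and }\tfrac12\La'\le\La(z)\le2\La'.
\]
We take $M$ and $\La_0$ from Lemma~\ref{hull} and set $N=\La_0^{1/p}$.

By Vitali's theorem, $O_0$ is covered up to a null set by disjoint cubes $C_j\subset O_0$, with radii $r_j$ and centers $z_j$, such that the numbers $\La_j=\La(z_j)\ge\La_0$ satisfy
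\[
\tfrac12\La_j\le\La\le2\La_j\ \text{ in }C_j,\qquad r_j\le\La_j^{-2}.
\]
On $C_j$ the map $(\na\tilde v,\tilde V)$ is continuous and takes values in the open hull of $\mathcal S_{\La_j}K_M^{\La_j}$. Let $\phi^j$ and $W^j$ be given by Lemma~\ref{ci} for this set. By the definition of $K_M^{\La_j}$ and \eqref{str},
\[
|\pa_i\phi^j|\le c\La^{1/p_i}\chi_{C_j},\qquad|W_i^j|\le c\La^{1-1/p_i}\chi_{C_j},\qquad|\phi^j|\le c\,r_j\La_j\le c\sqrt{r_j},
\]
with $c$ independent of $j$. The cubes are disjoint and $O$ is bounded, so $r_j\to0$. Hence $\phi=\sum_j\phi^j$ converges uniformly, and $\phi$ is bounded and continuous on the whole space. The series $\sum_j\na\phi^j$ and $W=\sum_jW^j$ converge in $L^1$.

The function $u=\tilde v+\phi$ is therefore bounded and satisfies
\[
u_t=\dv(\tilde V+W),\qquad H(\na u)\le c\La\in L^1(O).
\]
At almost every point, $\tilde V+W=b\,\mA(\na u)$ for some $b\in[M^{-1},M]$. A measurable choice is $b=|\tilde V+W|/|\mA(\na u)|$, with $b=1$ where the denominator vanishes. Thus $u$ is a weak solution to \eqref{model}.

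Since $u-v$ is continuous on $\overline O$, the solution $u$ has the same discontinuity as $v$. In case (ii) we also have $u\in C([-1,0];L^2(Q))$, $u$ is continuous for $t<0$, and $H(\na u)\le c/|t|$. Theorem~\ref{counter} is proved.

\section{Proof of Corollary~\ref{class}}

Every equation \eqref{model} satisfies \eqref{str} with suitable constants. Part (i) therefore follows from Theorem~\ref{holder} and Theorem~\ref{counter}(i).

We turn to part (ii). If $p\ge2$ and \eqref{C} holds, Theorem~\ref{holder} applies. If $p=q$, then \eqref{C} is automatic, so for sufficiency only the case $1<p=q<2$ remains. There \eqref{str} gives $\mathbf A\cdot\xi\ge c^{-1}|\xi|^p-c$ and $|\mathbf A|\le c(|\xi|^{p-1}+1)$. Locally bounded weak solutions to such equations are locally H\"older continuous by the theorem of Chen and DiBenedetto \cite{CD}, see also \cite[Chapter IV, Theorem 1.1]{D}.

In all other cases either \eqref{C} fails, or $p<2$ and $p<q$. Theorem~\ref{counter} then gives a discontinuous weak solution. Finally, for \eqref{dp} we have $p<q$ and $\tau=d/q$, so \eqref{C} is equivalent to $q\ge dp/(p-1)$.

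\end{document}
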